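# Growth of Eigenvalues for the Kohn and $\bar\partial$-Neumann Laplacians on Pseudoconvex Domains of Finite Type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega\subset\mathbb C^n$ be a smooth bounded pseudoconvex domain of finite type. We determine the eigenvalue counting functions of the $\bar\partial$-Neumann Laplacian on $\Omega$ and of the Kohn Laplacian on $b\Omega$, up to an arbitrarily small loss in the exponent. Both are given by an explicit integral built from the Levi form and from the contact of analytic discs with the boundary. This is a counterpart of the Fefferman–Phong formula for Hörmander vector fields, and it requires no convexity, maximal estimate or other structure of the Levi form. When the boundary is real analytic, we deduce that $\lambda_k=k^{1/\sigma+o(1)}$ for a rational number $\sigma\ge n$.

## 1. Introduction and Main Results

For $n\ge2$, let $\Omega=\{\rho<0\}$ be a bounded pseudoconvex domain in $\mathbb C^n$, where $\rho\in C^\infty(\mathbb C^n)$ and $d\rho\neq0$ on $b\Omega$. Our standing hypothesis is D'Angelo's finite type condition [DA]:

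**(F)** The order of contact of complex analytic curves with $b\Omega$ is bounded.

For $1\le q\le n-1$, the $\bar\partial$-Neumann Laplacian $\Box$ on $(0,q)$-forms is the self-adjoint operator of the quadratic form
$$Q(\alpha)=\|\bar\partial\alpha\|^2+\|\bar\partial^*\alpha\|^2 .$$
By Catlin's theorem [C2] it is subelliptic, so it has discrete eigenvalues $0<\lambda_1\le\lambda_2\le\cdots$. Put $N_q(\lambda)=\#\{k:\lambda_k\le\lambda\}$. For $1\le q\le n-2$, let $N_q^b(\lambda)$ be the counting function of the Kohn Laplacian $\Box_b$ on $(0,q)$-forms on $b\Omega$.

For sums of squares of real Hörmander vector fields, the growth of the eigenvalues is well understood. Métivier [M1] found the asymptotics in the equiregular case. On a closed manifold, Fefferman and Phong [FP] proved in general that
$$N(\lambda)\asymp\int\frac{dx}{|B(x,\lambda^{-1/2})|},\tag{1.1}$$
where $B(x,r)$ is the subunit ball. Chen and Chen [CC] obtained bounds and an asymptotic formula for the Dirichlet problem in terms of the generalized Métivier index. For real analytic structures, Colin de Verdière, Hillairet and Trélat [CHT] obtained $N(\lambda)\sim c\lambda^\gamma\log^k\lambda$ with $\gamma$ rational.

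Chen and Chen single out the Kohn Laplacian on weakly pseudoconvex hypersurfaces of finite type as the setting to which one would like to carry this theory [CC, Remark 1.4]. In the strongly pseudoconvex case the counting functions are asymptotic to multiples of $\lambda^n$ [M2, ST, BGS]. In $\mathbb C^2$, Nagel and Stein [NS] estimated the heat kernel of $\Box_b$. Fu [Fu] proved that $N_1(\lambda)\le C\lambda^{m+1}$ on domains of type $2m$ in $\mathbb C^2$, and that polynomial growth characterizes finite type there.

For $n\ge3$ the situation is different. Maximal estimates on $(0,1)$-forms fail unless the eigenvalues of the Levi form are comparable [De], so subunit balls no longer describe the operator. Moreover, the type may be attained along singular curves. To our knowledge, no formula for the order of growth was available under (F) alone, and the limit of $\log N_q(\lambda)/\log\lambda$ was not known to exist for real analytic boundaries.

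To state our formula, let $\mathbb B^q$ be the unit ball of $\mathbb C^q$. A *$q$-disc of radius $r$ centred at $z$* is a holomorphic map $g:\mathbb B^q\to\mathbb C^n$ such that $g(0)=z$, the map $r^{-1}g'(0)$ is an isometry, and $|g-z|\le2r$. For $p\in b\Omega$ define
$$\delta_q(p,r)=\inf\Big\{\sup|\rho\circ g|:\ g\text{ is a $q$-disc of radius $r$ centred at }p\Big\}.$$
Let $\mathcal L_p$ be the Levi form of $\rho$ on the complex tangent space at $p$, and set
$$I_q(\lambda)=\int_{b\Omega}\int_0^{1/\delta_q(p,\lambda^{-1/2})}\det(\tau\mathcal L_p+\lambda)\,d\tau\,dS(p).\tag{1.2}$$
This function increases with $\lambda$ and decreases with $q$. Another choice of $\rho$ changes it by a bounded factor.

**Theorem 1.1.** *Assume (F) and let $1\le q\le n-1$. For every $\eta>0$ and all sufficiently large $\lambda$,*
$$\lambda^{-\eta}\,I_q(\lambda^{1-\eta})\le N_q(\lambda)\le\lambda^{\eta}\,I_q(\lambda^{1+\eta}).$$

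The same integral governs the boundary operator.

**Theorem 1.2.** *Assume (F), let $1\le q\le n-2$, and put $q^*=\min(q,n-1-q)$. For every $\eta>0$ and all sufficiently large $\lambda$,*
$$\lambda^{-\eta}\,I_{q^*}(\lambda^{1-\eta})\le N_q^b(\lambda)\le\lambda^{\eta}\,I_{q^*}(\lambda^{1+\eta}).$$

**Corollary 1.1.** *The upper and lower limits of $\log N_q(\lambda)/\log\lambda$ as $\lambda\to\infty$ equal those of $\log I_q(\lambda)/\log\lambda$. The same holds for $N_q^b$ and $I_{q^*}$.*

For a real analytic boundary, (F) is automatic [DF2, DA], and the two limits agree.

**Theorem 1.3.** *Let $\Omega$ be a bounded pseudoconvex domain with smooth real analytic boundary. There are rational numbers $\sigma_1\ge\dots\ge\sigma_{n-1}\ge n$ such that*
$$N_q(\lambda)=\lambda^{\sigma_q+o(1)},\qquad N_q^b(\lambda)=\lambda^{\sigma_{q^*}+o(1)}.$$
*In particular, the eigenvalues of $\Box$ on $(0,q)$-forms satisfy $\lambda_k=k^{1/\sigma_q+o(1)}$.*

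**Remark 1.1.** The pairs $(p,\tau)$ in (1.2) parametrize the characteristic cone, and the determinant is a density of states, as in the work of Menikoff and Sjöstrand [MS]. The cut-off admits the frequency $\tau$ at $p$ when some $q$-disc of radius $\lambda^{-1/2}$ stays within about $1/\tau$ of the boundary. For $n=2$, the quantity $r^2\delta_1(p,r)$ is comparable to the volume of the subunit ball, and (1.2) has the form (1.1).

**Remark 1.2.** The theorems determine the exponent of growth. They do not give a leading constant or detect logarithmic factors. The threshold for $\lambda$ comes from a compactness argument and is not effective.

The proof compares both $N_q$ and $I_q$ with the number of disjoint algebraic charts on which a natural Kähler form is nondegenerate. The main step is to show that there are enough such charts (Proposition 5.1). If a chart is degenerate, a rescaling limit is an algebraic variety fibred by curves along which the Levi form vanishes. Moving far along these curves gives a better chart, so an extremal chart must be nondegenerate.

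Several of our tools have earlier sources. Writing a Taylor polynomial as a Hermitian form in holomorphic monomials is D'Angelo's method [DA]. The quantities $a_k$ in Section 5 are modelled on Zakharyuta's directional Chebyshev constants. The bounded weights and the pairing with analytic discs in Section 6 go back to Catlin [C1, C2]. Section 3 follows ideas of Herbort [He] and Błocki [B1, B2].

The paper is organized as follows. Section 2 collects preliminaries. Section 3 introduces a pluripotential notion of closeness of two points. Section 4 proves a Liouville theorem for Hermitian forms, and Section 5 constructs the charts. Theorem 1.1 is proved in Section 6, and Theorems 1.2 and 1.3 in Section 7. Section 8 contains examples.

## 2. Preliminaries

Throughout, $\lambda$ is large, $r=\lambda^{-1/2}$ and $\mathbb B=\mathbb B^n$. We write $a\asymp b$ for comparability up to constants. We write $a\lessapprox b$ if $a\le L(\lambda)\,b$ for a function $L(\lambda)=\lambda^{o(1)}$ which is independent of the points, sets and maps under discussion. If $\lessapprox$ occurs in a hypothesis, the function $L$ in the conclusion may depend on the one in the hypothesis.

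Let $\mathcal L\rho$ denote the full complex Hessian. Pseudoconvexity implies that, in a neighbourhood of $\overline\Omega$,
$$\mathcal L\rho(\xi)\ge-C|\xi|\,|\partial\rho(\xi)|-C|\rho|\,|\xi|^2\qquad(\xi\in\mathbb C^n).\tag{2.1}$$

### 2.1. Estimates for the $\bar\partial$-Neumann problem

Let $\bar\nabla\alpha$ be the collection of all $\bar z$-derivatives of the coefficients of $\alpha$. Let $\operatorname{tr}_q\phi$ be the sum of the $q$ smallest eigenvalues of $\mathcal L\phi$.

**Proposition 2.1.** *Let $\alpha$ be a $(0,q)$-form in the domain of $Q$.*

(a) *We have $\|\bar\nabla\alpha\|^2\le Q(\alpha)$. If $\phi$ is smooth and plurisubharmonic near $\operatorname{supp}\alpha$ and $0\le\phi\le M$, then $\int\operatorname{tr}_q\phi\,|\alpha|^2\le eM\,Q(\alpha)$.*

(b) *There is $A\ge1$ such that, for large $\lambda$ and all $p\in b\Omega$,*
$$\int_{\{\rho>-\lambda^{-A}\}}|\alpha|^2\le\lambda^{-2}Q(\alpha),\qquad\delta_q(p,r)\ge\lambda^{-A}.$$

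(c) *If two $L^2$ forms $\beta,\beta'$ have supports at distance $s$, then $|\langle e^{-t\Box}\beta,\beta'\rangle|\le e^{-cs^2/t}\|\beta\|\,\|\beta'\|$.*

*Proof.* For (a), see [St, Chapter 2].

By [C2], $\|\alpha\|_{W^{\epsilon_0}}^2\le CQ(\alpha)$ for some $0<\epsilon_0<1/2$, in every degree $q\ge 1$. Hardy's inequality then gives the first part of (b). By [C1], this estimate excludes sequences of $1$-discs of radii $r\to0$ on which $|\rho|=O(r^\tau)$ with $\tau>1/\epsilon_0$. Since $\delta_q\ge\delta_1$, the second part follows.

Part (c) is the Davies–Gaffney estimate. Multiplication by a real Lipschitz function preserves the domain of $Q$. For such a function $\chi$ and $\beta_t=e^{-t\Box}\beta$ we therefore have
$$\tfrac d{dt}\|e^\chi\beta_t\|^2=-2\operatorname{Re}Q(\beta_t,e^{2\chi}\beta_t)\le C\|\nabla\chi\|_\infty^2\|e^\chi\beta_t\|^2.$$
Take $\chi$ proportional to the distance from $\operatorname{supp}\beta$ and optimize. ∎

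### 2.2. Algebraic functions

A holomorphic function $u$ is *algebraic of degree $\le d$* if $P(w,u(w))=0$ for a nonzero polynomial $P$ of degree at most $d$. This class is closed under locally uniform limits, and hence under restriction to affine subspaces. In one variable such a function is constant or at most $d$-valent. Cartwright's inequality [Ha, Chapter 2] therefore gives the following.

**Proposition 2.2.** *If $u$ is holomorphic on the unit disc and algebraic of degree $\le d$, then*
$$|u(t)|\le C_d(1-|t|)^{-2d}\max_{0\le k\le d}|u^{(k)}(0)|.$$

Applying this on complex lines and along chains of balls, we see that a family of algebraic functions of degree $\le d$ on a domain in $\mathbb C^n$ is normal as soon as it is bounded on one ball.

### 2.3. The integral $I_q$ as a Monge–Ampère mass

Let $\mathbf n(p)$ be the outer unit normal. For $t>0$ put
$$\omega_\lambda=dd^c\big(-\log(-\rho)+\lambda|z|^2\big),$$
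$$X(\lambda,t)=\Omega\setminus\{p-s\,\mathbf n(p):\ p\in b\Omega,\ 0<s<t\,\delta_q(p,r)\}.$$

**Lemma 2.1.** *For each fixed $t$,*
$$\int_{X(\lambda,t)}\omega_\lambda^n\asymp I_q(\lambda)\ge c\lambda^n.$$
*Moreover, there is $t_0$ with the following properties.*

(a) *Each $x\in X(\lambda,t_0)$ is the centre of a $q$-disc of radius $r$ on which $\rho\le-\lambda^{-A}$.*

(b) *If $x\in\Omega$ is the centre of a $q$-disc of radius $r$ on which $|\rho|\le3|\rho(x)|$, then $x\in X(\lambda,1/t_0)$.*

*Proof.* Split $\xi=\xi^T+\xi^N$ into its complex tangential and complex normal parts at $p$. At the point $p-s\,\mathbf n(p)$,
$$\mathcal L\rho(\xi)=\mathcal L_p(\xi^T)+O(|\xi||\xi^N|+s|\xi|^2),\qquad\partial\rho(\xi)=\partial\rho_p(\xi^N)+O(s|\xi|).$$
Hence
$$\omega_\lambda(\xi)\asymp s^{-1}\mathcal L_p(\xi^T)+s^{-2}|\xi^N|^2+\lambda|\xi|^2 .$$
The points at distance at least $r$ from $b\Omega$ contribute $O(\lambda^n)$ to the mass. For $s<r$ the density is comparable to $s^{-2}\det(s^{-1}\mathcal L_p+\lambda)$, and we substitute $\tau=1/s$. Linear tangent discs give $\delta_q\le Cr^2$. Thus $I_q\ge c\lambda^n$, and the range $\tau\le1/r$ is negligible in (1.2). This proves the first assertion.

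Near the boundary, (a) and (b) follow by translating discs along $\mathbf n(p)$ and using Proposition 2.1(b). Away from the boundary they are trivial. ∎

## 3. Extremal functions of small balls

In Sections 3 and 5 we fix a point of $\overline\Omega$ and take it as the origin. All estimates are uniform in this choice. Put $R=8^{n+1}$ and
$$B=\{|z|<r\},\qquad U=\Omega\cap RB,\qquad Z=\{z\in\overline B:\rho(z)\le-\lambda^{-A}\}.$$

By [DF1] there is a continuous plurisubharmonic function $\psi_0\asymp-|\rho|^\kappa$ on $\Omega$, with $0<\kappa<1$. Thus
$$\psi=\max\big(\psi_0,\ |z|^2/(Rr)^2-1\big)$$
is a bounded exhaustion function of $U$. Call a point *deep* if $\psi\le-\lambda^{-A}$ there. Deep points are at distance at least $\lambda^{-C}$ from $bU$. We fix $\varepsilon=\lambda^{-A'}$, with $A'$ sufficiently large in terms of $A,\kappa,n$.

For deep $x$, let $B_x$ be the closed ball of radius $\varepsilon$ about $x$, and put
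$$u_x=\sup\{v\text{ plurisubharmonic on }U:\ v\le0,\ \ v\le-1\text{ on }B_x\}.$$
This function is continuous and plurisubharmonic, and tends to $0$ at $bU$. The measure $(dd^cu_x)^n$ is carried by $B_x$, and its mass lies between $c(\log\lambda)^{-n}$ and $C$ (see [Kl]).

We write
$$x\sim y\quad\text{if}\quad|u_x(y)|\gtrapprox1.$$
By the definition of $u_x$,
$$|u_x|\le C|\psi|/|\psi(x)|.\tag{3.1}$$
Since $|\psi|\ge c\lambda^{-\kappa A}$ on $Z$, every point reached from $Z$ by a bounded number of steps $\sim$ is deep.

**Lemma 3.1.** *Let $x$ be deep, and let $U'=\{z\in U:\operatorname{dist}(z,bU)>2\varepsilon\}$.*

(a) *If $v\le0$ is plurisubharmonic on $U'$ and $v\le-1$ on $B_x$, then $v\le u_x+1/\lambda$ on $U'$.*

(b) *If $y\in U'$ and $|y'-y|\le\varepsilon$, then $2|u_x(y')|\ge|u_x(y)|-1/\lambda$.*

(c) *If $\phi$ is bounded and plurisubharmonic on $U$, then $\int_U|u_x|^n(dd^c\phi)^n\le C(\operatorname{osc}\phi)^n$.*

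(d) *On deep points the relation $\sim$ is symmetric and transitive.*

*Proof.* (a) By (3.1), $u_x>-1/\lambda$ within distance $3\varepsilon$ of $bU$. So $\max(v-1/\lambda,u_x)$, extended by $u_x$, competes in the definition of $u_x$.

(b) The three circles theorem gives $u_x\le-1/2$ within distance $2\varepsilon$ of $x$. Apply (a) to $2u_x(\,\cdot+y'-y)$.

(c) We use Błocki's inequality [B1]: if $u,v$ are bounded negative plurisubharmonic functions and $u\to0$ at $bU$, then
$$\int_U|u|^n(dd^cv)^n\le n!\,\|v\|_\infty^{n-1}\int_U|v|\,(dd^cu)^n.\tag{3.2}$$
Take $u=u_x$ and $v=\phi-\sup\phi$.

(d) Let $x\sim y$. By (b), $u_x\le-\gamma$ on $B_y$ for some $\gamma\gtrapprox1$. Then $u_x\le\gamma u_y$, which gives transitivity. Next, (3.2) with $u=u_x$ and $v=u_y$ gives
$$\gamma^n(\log\lambda)^{-n}\le C\max_{B_x}|u_y|.$$
By (b) again, $y\sim x$. ∎

Let $K$ be the Bergman kernel of $U$, and put
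$$k_x(z)=\log\frac{|K(z,x)|^2}{K(x,x)}\le\log K(z,z).$$

**Lemma 3.2.** *There is $c_0>0$, depending only on $n$, such that for $x\in Z$ every point $z$ of the compact set*
$$S(x)=\{z\in Z:\ k_x(z)\ge\log K(z,z)-6c_0\}$$
*satisfies $x\sim z$.*

*Proof.* Let $\mathcal G_x$ be the pluricomplex Green function of $U$ with pole $x$. Błocki [B2, Section 4] proved that if $\{\mathcal G_x<-1\}$ and $\{\mathcal G_z<-1\}$ are disjoint, then
$$|K(z,x)|^2\le(1-c_n)K(z,z)K(x,x),$$
where $c_n>0$ depends only on $n$. For small $c_0$, the two sets therefore have a common point $y$.

Since $\operatorname{diam}U\le1$, we have $|\log\varepsilon|\,u_x\ge\log|\cdot-x|$, with equality on $bB_x$. Hence the function equal to $\log|\cdot-x|$ on $B_x$ and to $|\log\varepsilon|\,u_x$ elsewhere is plurisubharmonic. It is at most $\mathcal G_x$, so $|u_x(y)|\ge1/|\log\varepsilon|$. Thus $x\sim y$, and likewise $z\sim y$. Now use Lemma 3.1(d). ∎

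## 4. A Liouville theorem for Hermitian forms

The next result says that the null foliation of a semipositive form on an algebraic variety is holomorphic. It is related to Burns's theorem on Monge–Ampère foliations with parabolic leaves [Bu]. It is essential that positivity holds on the whole variety.

**Proposition 4.1.** *Let $Y\subset\mathbb C^N$ be an irreducible algebraic variety which lies in no affine hyperplane. Let $H$ be a Hermitian form on $\mathbb C^N$ which is nonnegative on all tangent spaces of $Y_{\rm reg}$. Then, for $y$ in a dense open subset of $Y_{\rm reg}$,*
$$v\in T_yY,\quad H(v,v)=0\qquad\Longrightarrow\qquad H(v,\cdot)=0\ \text{ on }\mathbb C^N.$$

*Proof.* The function $\mathcal H(y)=H(y,y)$ is plurisubharmonic on $Y_{\rm reg}$. On the dense open set where its Levi form has maximal rank, the kernel is tangent to a real analytic foliation by complex submanifolds [BK]. Let $v\ne0$ be a null vector at a point of this set.

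Cutting the leaves by parallel affine subspaces, we obtain a local foliation by complex curves, one of which is tangent to $v$. Parametrize these curves by a real analytic map $\Phi(s,t)$, holomorphic in $t$, such that $\Phi_t(0,0)=v$ and $s\mapsto\Phi(s,0)$ is a real chart of $Y$. Here $s\in\mathbb R^l$ and $l=2\dim Y$.

We have $H(\Phi_t,\Phi_t)=0$. By polarization in $t$, the form $H$ vanishes on the direction space of the affine span $\Sigma_s$ of the curve $\Phi(s,\cdot)$. After moving the origin of $s$ slightly, we may assume that $\Sigma_s$ has constant dimension and depends analytically on $s$. This is harmless, because our conclusion will be an identity between analytic functions. Extend $\Phi$ and $\Sigma_s$ holomorphically to complex $s$. Then $\Phi(s,t)\in Y\cap\Sigma_s$.

Near $\Phi(0,0)$, the set $Y\cap\Sigma_0$ is tangent to the null foliation and lies in one cutting subspace. It therefore equals the curve $\Phi(0,\cdot)$. It follows that the graph of $\Phi$ is a full-dimensional piece of an irreducible component $V$ of $\{(s,y):y\in Y\cap\Sigma_s\}$, with $\dim V=l+1$.

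Close $V$ up in the fibres $\mathbb P^N$. Its part at infinity has dimension at most $l$, so it has finite fibres outside a proper analytic set of parameters $s$. Choose a real $s_0$ near $0$ outside this set, and a linear form $\zeta$ which vanishes at none of the points at infinity over $s_0$. For a small ball $W$ about $s_0$, the map $(s,\zeta):V\to W\times\mathbb C$ is proper, and hence a finite branched covering.

Let $u(s,\zeta)$ be the sum of $\mathcal H$ over the fibre, counted with multiplicity. It is continuous and plurisubharmonic. For real $s$ the function $\mathcal H$ is real affine on $\Sigma_s$, so $u(s,\cdot)$ is harmonic.

Let $\bar u$ be the mean of $u$ over rotations of $\zeta$, and take $M>\sup_Wu(s,0)$. The complete Hartogs domain $\{\bar u<M\}$ is pseudoconvex, so minus the logarithm of its radius is plurisubharmonic in $s$ or identically $-\infty$. It equals $-\infty$ for real $s$. The real points are not pluripolar, so it is identically $-\infty$.

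Thus $\bar u(s,\cdot)$ is bounded above, hence constant, and $u(s,\cdot)$ is harmonic for every $s\in W$. Off the branch locus each summand of $u(s,\cdot)$ is subharmonic, so each is harmonic.

We conclude that $H(\Phi_t,\Phi_t)=0$ for all complex $(s,t)$. By semipositivity, $H(\Phi_t,\partial\Phi)=0$ for every first derivative $\partial\Phi$. Polarization in all the variables gives
$$H\big(\Phi_t(s,t),\partial\Phi(s',t')\big)=0.$$
The vectors $\partial\Phi(s',t')$ span $\mathbb C^N$, so $H(v,\cdot)=0$. ∎

## 5. Construction of nondegenerate boxes

Fix an integer $D\ge2$ so large that $r^{D-1}=o(|\rho|)$ uniformly on deep points. Any $n+1$ polynomials of degree $\le D$ on $\mathbb C^n$ satisfy a nontrivial polynomial relation whose degree is at most some $d=d(n,D)$.

Consider an ellipsoid $E=\{h_2<0\}\subset\frac R4B$, where
$$h_2(z)=\sum_{a=1}^n\frac{|z_a-z_a^E|^2}{e_a^2}-1,\qquad e_a\ge\varepsilon.$$
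Put $h_1=\rho$ and
$$\phi_E=-\log(\varepsilon-\rho)+\lambda|z|^2+\log(2+h_2).$$
By (2.1), the sum of the first two terms is plurisubharmonic on $U$, and so is the third term. On $U$ we have $|\phi_E|\le C\log\lambda$ and $dd^c\phi_E\le\lambda^Cdd^c|z|^2$. Also
$$dd^c\phi_E\ge\tfrac14dd^ch_2\ \text{ on }U\cap E,\qquad dd^c\phi_E\asymp\omega_\lambda+dd^c\log(2+h_2)\ \text{ at deep points}.\tag{5.1}$$

An *$E$-box* is a holomorphic map $F:\mathbb B\to\Omega\cap E$ with the following three properties.

1. $G\circ F=\mathrm{id}$ for some polynomial map $G$ of degree $\le D$.
2. For $a\le q$, the $a$-th component is $F_a(w)=F_a(0)+s_aw_a$, with $s_a>0$.
3. For $i=1,2$, we have $|h_i\circ F-h_i(F(0))|\le\frac12|h_i(F(0))|$ on $\mathbb B$.

By property 1, $F$ is injective, and $P\circ F$ is algebraic of degree $\le d$ for every polynomial $P$ of degree $\le D$. We call a box

- *attached to $x$* if $x\sim y$ for all $y\in F(\mathbb B)$;
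- *thick* if $|F'(0)v|\ge\lambda^{-C}|v|$ for all $v$;
- *nondegenerate* if $F^*dd^c\phi_E\gtrapprox dd^c|w|^2$ on $\mathbb B$.

A nondegenerate box is thick, and its image has $(dd^c\phi_E)^n$-mass $\gtrapprox1$.

### 5.1. From a box to a nondegenerate box

**Proposition 5.1.** *Let $x\in Z$, $j\le q$ and $\zeta\in\mathbb C$. For an $E$-box $F$ put*
$$m(F)=\frac{s_j}{s_j+|F_j(0)-\zeta|}\prod_{a\le q,\ a\ne j}\frac{s_a}{e_a}.$$
*Suppose there is a thick $E$-box attached to $x$, with $m\gtrapprox1$, on which $h_2\le-1/2$. Then there is a nondegenerate $E$-box attached to $x$ with $m\gtrapprox1$.*

*Proof.* Relabel the first $q$ coordinates so that $j=q$.

**Step 1. An extremal box.** List the monomials of degree $\le D$ as
$$p_0=1,\quad p_1=z_1,\ \dots,\ p_n=z_n,\quad p_{n+1},\ \dots,\ p_N.$$
For a box $F$, let $\|P\|_F^2$ be the mean of $|P\circ F|^2$ over $\frac12\mathbb B$. Let $a_k(F)$ be the distance in this norm from $p_k$ to the span of $p_0,\dots,p_{k-1}$. Put
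$$\gamma(F)=\inf_{\frac12\mathbb B}|u_x\circ F|,\qquad\theta=\frac1{4d+1}.$$
Fix a small $\eta>0$ and define
$$\mathcal E(F)=\gamma(F)\,m(F)\,|h_2(F(0))|\prod_{k=1}^Na_k(F)^{\eta\theta^k}.$$

All the factors are at most $1$. The given box is thick, so it maps $\frac14\mathbb B$ onto a set containing a ball of radius $\lambda^{-C}$. Hence it has $a_k\ge\lambda^{-C}$ for all $k$.

Choose a box $F$ with $\mathcal E(F)\ge\frac12\sup\mathcal E$. For large $\lambda$,
$$\gamma(F),\ \ m(F),\ \ |h_2(F(0))|\ \ge\ \lambda^{-C\eta},\tag{5.2}$$
with $C$ independent of $\eta$. By (3.1), $F(\frac12\mathbb B)$ consists of deep points. Set
$$\Theta=F^*dd^c\big(-\log(-h_1)-\log(-h_2)\big)+\sum_{a<q}dd^c|w_a|^2 .$$

*Claim.* There is $c_\eta>0$ such that, for large $\lambda$, the ball $\frac12\mathbb B$ contains a ball of radius $c_\eta$ on which $\Theta\ge c_\eta\,dd^c|w|^2$ and each $h_i\circ F$ oscillates by at most $\frac14|h_i(F(0))|$.

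The claim implies the proposition. By (5.1) and (5.2), $\Theta\le\lambda^{C\eta}F^*dd^c\phi_E$ on $\frac12\mathbb B$. Restrict $F$ to the ball of the claim and rescale. We obtain a box with the required properties up to factors $\lambda^{C\eta}$. It remains to let $\eta$ tend to $0$ slowly as $\lambda\to\infty$.

Suppose that the claim is false. Then there are $\lambda_\nu\to\infty$, corresponding data, and boxes $F^\nu$ chosen as above, for which the claim fails with constant $1/\nu$. We pass to subsequences freely.

**Step 2. The limit variety.** Apply the Gram–Schmidt process to the $p_k$ in the norm $\|\cdot\|_{F^\nu}$. This gives orthonormal polynomials $1,P_1^\nu,\dots,P_N^\nu$. Put
$$\Psi^\nu=(P_1^\nu,\dots,P_N^\nu),\qquad f^\nu=\Psi^\nu\circ F^\nu .$$
Every polynomial of degree $\le D$ is an affine function of $y=\Psi^\nu(z)$, and the size of its coefficients is its norm. In particular, $z$ is an affine function of $y$ with coefficients $O(r)$. For $a\le q$, the component $f_a^\nu$ is a fixed multiple of $w_a$.

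By Proposition 2.2 we may assume that $f^\nu\to f$ locally uniformly on $\mathbb B$. The functions $1,f_1,\dots,f_N$ are orthonormal and algebraic. Passing to the limit in $G^\nu\circ F^\nu=\mathrm{id}$ gives an affine map $\mathsf G$ with $\mathsf G\circ f=\mathrm{id}$. The Zariski closure $Y$ of $f(\mathbb B)$ is therefore irreducible, has dimension $n$, and lies in no hyperplane.

Let $\Delta^\nu(w)$ be the product of the leading coefficients and discriminants of the minimal polynomials of the $f_k^\nu$. After normalization, $\Delta^\nu$ converges to a nonzero polynomial. Let $\Delta$ be a nonzero multiple of this limit such that $Y^\circ=Y\cap\{\Delta\circ\mathsf G\ne0\}$ is a connected unbranched covering of $\{\Delta\ne0\}$.

For large $\nu$, the map $f^\nu$ continues analytically along any given compact path in $\{\Delta\ne0\}$. The continuations stay in the algebraic set $\Psi^\nu(\mathbb C^n)$. By Proposition 2.2 they converge to the continuation of $f$.

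Let $\widetilde Y$ be the universal cover of $Y^\circ$, with any base point over $f(\frac12\mathbb B)$. We have shown that on each compact subset of $\widetilde Y$ there are, for large $\nu$, holomorphic maps $\Xi^\nu$ into $\mathbb C^n$ such that
$$\Psi^\nu\circ\Xi^\nu\to y,\qquad\Xi^\nu=O(r),\qquad\Xi^\nu=F^\nu\circ\mathsf G\ \text{ near the base point}.\tag{5.3}$$

**Step 3. The limit Hermitian forms.** Replace $h_i$ by its Taylor polynomial of degree $D$ at $0$, and divide by $|h_i(F^\nu(0))|$. By the choice of $D$, the resulting error tends to $0$ in $C^2$ on sets where $z=O(r)$. In the variable $y$ we obtain a linear combination of $1,y_k,\bar y_l,y_k\bar y_l$.

Its coefficients are bounded as $\nu\to\infty$. Indeed, it is bounded along $f^\nu$ by property 3, and the functions $1,f_k,\bar f_l,f_k\bar f_l$ are linearly independent. We may therefore assume that, locally in $C^2$ on $\widetilde Y$,
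$$\frac{h_i\circ\Xi^\nu}{|h_i(F^\nu(0))|}\longrightarrow\tilde h_i(y)=b_i+\operatorname{Re}\beta_i(y)+H_i(y,y),$$
where $b_i$ is real, $\beta_i$ is linear and $H_i$ is Hermitian. On $f(\mathbb B)$ we have $\tilde h_i\le-1/2$.

Pull (2.1) back by $\Xi^\nu$, divide by $|\rho(F^\nu(0))|$, and use $d\Xi^\nu=O(r)$. In the limit, $H_1\ge0$ on the tangent spaces of $Y^\circ$, and by continuity on those of all of $Y_{\rm reg}$. The same holds for $H_2$, since $h_2$ is plurisubharmonic.

The forms $\Theta$ converge to the pull-back under $f$ of the sum of semipositive terms
$$\sum_{i=1}^2\left(\frac{H_i(v,v)}{|\tilde h_i|}+\frac{|\partial\tilde h_i(v)|^2}{\tilde h_i^2}\right)+c\sum_{a<q}|v_a|^2 .$$
Because the claim fails, this limit is degenerate at every point of $f(\frac12\mathbb B)$. By Proposition 4.1, on a dense open subset its null vectors satisfy $H_i(v,\cdot)=0$. They then also satisfy $\beta_i(v)=0$, and $v_a=0$ for $a<q$. Hence the linear map
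$$\pi(y)=\big(H_1(y,\cdot),\ H_2(y,\cdot),\ \beta_1(y),\ \beta_2(y),\ y_1,\dots,y_{q-1}\big)$$
has generic rank less than $n$ on $Y$. Note that $\tilde h_1$ and $\tilde h_2$ are functions of $\pi$.

**Step 4. A competing box.** Let $k\ge q$ be the first index for which $(\pi,y_1,\dots,y_k)$ has rank $n$ on $Y$. Then $\pi'=(\pi,y_1,\dots,y_{k-1})$ has rank $n-1$. Choose $n-1$ components $\ell=(\ell_1,\dots,\ell_{n-1})$ of $\pi'$ which have rank $n-1$. We take the first of them to be $y_1,\dots,y_{q-1}$, followed by $y_q$ if $k>q$. Put $t=y_k$.

Outside the zero set of a nonzero polynomial $\Delta'(\ell,t)$, the map $(\ell,t)$ is a finite unbranched covering by points of $Y^\circ$. In the local coordinates $(\ell,t)$, the map $\pi'$ is independent of $t$. So are $\tilde h_1$ and $\tilde h_2$.

Choose the base point in $f(\frac12\mathbb B)$, with coordinates $(\ell^0,t^0)$, so that neither $\Delta'$ nor its leading coefficient in $t$ vanishes there. For suitable $T_0$ and small $c>0$, the polynomial $\Delta'$ has no zeros on
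$$\{|\ell-\ell^0|\le2c,\ |t|\ge T_0\}.$$
We may also assume that it has none when $|\ell-\ell^0|\le2c$ and $t$ is near a fixed path from $t^0$ to $2T_0$. Continue the inverse of $(\ell,t)$ along this path, and then over the universal cover of $\{|t|\ge T_0\}$.

For a large number $T$, consider the chart $\overline{\mathbb B}\to\widetilde Y$ whose coordinates are
$$w=\Big(\frac{\ell-\ell^0}{c},\ \frac{t-T}{cT}\Big),$$
with the last entry moved to position $q$ if $k=q$. If $c$ is small, each $\tilde h_i$ oscillates by less than $1/8$ on this chart, whatever the value of $T$.

Fix $T$ and compose the chart with $\Xi^\nu$. By (5.3), the same affine coordinates $w$, applied to $\Psi^\nu$, invert this composition up to an error tending to $0$. After a reparametrization tending to the identity, we therefore obtain an $E$-box $\widehat F^\nu$ for all large $\nu$.

**Step 5. The competing box is better.** We compare the factors of $\mathcal E$ for $\widehat F^\nu$ and $F^\nu$ in the limit $\nu\to\infty$. The constants below may depend on all the limit data, but not on $T$.

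(i) The ratio of the values of $a_l$ tends to the distance from $y_l$ to $\operatorname{span}(1,y_1,\dots,y_{l-1})$ in the norm of the new chart.

- For $l<k$, this distance is positive and independent of $T$.
- For $l=k$, it is at least $cT$, because the earlier coordinates do not depend on $t$.
- For $l>k$, it is at least $cT^{-2d}$.

To see the last point, let $P$ be an affine function of $y$. On the new chart it is algebraic of degree $\le d$, being a limit of such functions. For fixed $\ell$, apply Proposition 2.2 on the disc $|t-T|<T-T_0$. This bounds $P$ on a fixed neighbourhood of $(\ell^0,2T_0)$ by $CT^{2d}$ times its new norm. The supremum over that neighbourhood is a norm on affine functions, and so is equivalent to the old norm.

(ii) The ratio of the values of $|h_2|$ at the centres is at least $1/2$.

(iii) The ratio of the values of $m$ is bounded below. Indeed, $s_1,\dots,s_{q-1}$ change by constant factors. If $k>q$, so does $s_q$, and $F_q(0)$ moves by at most $s_q$. If $k=q$, then $s_q$ is multiplied by $cT$, and $F_q(0)$ moves by at most $CTs_q$.

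(iv) The ratio of the values of $\gamma$ is at least $c/\log T$. To prove this, note that $\tilde h_i<0$ throughout the continuation in Step 4. Hence
$$v=\frac{u_x\circ\Xi^\nu}{\gamma(F^\nu)}$$
is defined, plurisubharmonic and nonpositive on any compact part of it, for large $\nu$. Near the base point, $v\le-1$.

Fix $\ell$. The two-constants theorem along the fixed path gives $v\le-c$ on a fixed disc about $t=2T_0$. Now use the variable $\xi=\log(t/T_0)$, and the disc whose centre and radius both equal $\log(T/T_0)$. Seen from points within distance $1$ of the centre, a fixed small disc about $\xi=\log2$ has harmonic measure at least $c/\log T$. Thus $v\le-c/\log T$ on the new chart.

Since $2d\sum_{l>k}\theta^l\le\theta^k/2$, these four estimates give
$$\liminf_{\nu\to\infty}\frac{\mathcal E(\widehat F^\nu)}{\mathcal E(F^\nu)}\ge\frac{c\,T^{\eta\theta^k/2}}{\log T}.$$
For large $T$ the right side exceeds $2$. This contradicts the choice of $F^\nu$ and proves the claim. ∎

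### 5.2. Boxes with $q$ long directions

Write $z'=(z_1,\dots,z_q)$ and $E_*=8^{q+1}B$.

**Proposition 5.2.** *Let $x\in Z$, and let $S\subset Z$ be a compact set with $x\sim y$ for all $y\in S$. Suppose that the projection of $S$ to the $z'$-space has measure $\gtrapprox r^{2q}$. Then there is a nondegenerate $E_*$-box attached to $x$ with $s_1,\dots,s_q\gtrapprox r$.*

*Proof.* Let $S_0\subset\mathbb C^q$ be the projection of $S$. By Fubini's theorem there are sets $S_j\subset\mathbb C^{q-j}$, for $1\le j\le q$, with two properties. The set $S_j$ has measure $\gtrapprox r^{2(q-j)}$, and the slice of $S_{j-1}$ over each point of $S_j$ has area $\gtrapprox r^2$. The last set $S_q$ is a point.

For $b\in S_j$, let $E_j(b)$ be the following ellipsoid. Its centre has $(z_{j+1},\dots,z_q)=b$ and all other coordinates zero. Its semi-axes are $8^{j+1}\varepsilon$ in the directions $j+1,\dots,q$, and $8^{j+1}r$ in the other directions.

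We prove by induction on $j$ that, for every $b\in S_j$, there is a thick $E_j(b)$-box attached to $x$ with $s_a\gtrapprox e_a$ for all $a\le q$. For $j\ge1$ it will be nondegenerate. The case $j=q$ is the proposition.

For $j=0$, take $F(w)=y+\varepsilon w$, where $y\in S$ lies over $b$. This box is attached to $x$ by Lemma 3.1(b).

Now let $j\ge1$, $b\in S_j$ and $E=E_j(b)$. Let $\zeta$ belong to the slice of $S_{j-1}$ over $b$. The ellipsoid $E_{j-1}(\zeta,b)$ lies in the concentric quarter of $E$. So the box supplied by the induction hypothesis is an $E$-box satisfying the assumptions of Proposition 5.1. That proposition gives a nondegenerate $E$-box $F^\zeta$, attached to $x$, with $s_a\gtrapprox e_a$ for $a\ne j$ and
$$F^\zeta(\mathbb B)\subset\{|z_j-\zeta|\le Ls^*\}.$$
Here $s^*=\sup_\zeta s_j(F^\zeta)$ and $L=\lambda^{o(1)}$.

The slice contains $\gtrapprox(r/s^*)^2$ points at mutual distance at least $3Ls^*$. The corresponding boxes are disjoint, and each has $(dd^c\phi_E)^n$-mass $\gtrapprox1$. They are all attached to $x$, so their total mass is $\lessapprox1$ by Lemma 3.1(c). Therefore $s^*\gtrapprox r$, which completes the induction. ∎

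## 6. Proof of Theorem 1.1

### 6.1. Choice of the boxes

Cover $\overline\Omega$ by balls $\frac12B$, where the balls $B$ have radius $r$ and centres in $\overline\Omega$, and the balls $RB$ have bounded overlap. In each ball we use the notation of Sections 3 and 5.

Call $x\in Z$ *wide* if the projection of $S(x)$ to some coordinate $q$-plane has measure at least $r^{2q}(\log\lambda)^{-4q}$. By Lemma 3.2, Proposition 5.2 applies to every wide point, after a permutation of the coordinates.

It also applies to every $x\in X(\lambda,t_0)\cap\frac12B$. Indeed, let $g$ be the disc of Lemma 2.1(a), and put $S=g(\{|w|\le c\})$ for a small constant $c$. Some coordinate projection of $S$ has measure $\asymp r^{2q}$. The three circles theorem for $u_x\circ g$ gives $|u_x|\ge c/\log\lambda$ on $S$.

Choose one box for each point of these two kinds. From them select a maximal subfamily $F^1,\dots,F^{J_B}$ with disjoint images. Thickness gives $J_B\le\lambda^C$. Every chosen box meets a selected one. So by Lemma 3.1(d), there is $L=\lambda^{o(1)}$ such that the set
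$$X_B=\overline B\cap\bigcup_{k\le J_B}\big\{|u_{F^k(0)}|\ge1/L\big\}$$
contains $X(\lambda,t_0)\cap\frac12B$, and contains $S(x)$ for every wide $x$.

Put $J=\sum_BJ_B$. We shall prove that, for a constant $c_1>0$ and some $\lambda'\lessapprox\lambda$,
$$I_q(\lambda)\lessapprox J\lessapprox I_q(\lambda'),\qquad N_q(c_1\lambda)\lessapprox J\lessapprox N_q(\lambda').\tag{6.1}$$
Since $I_q$ and $N_q$ are increasing, Theorem 1.1 follows.

### 6.2. Comparison of $J$ with $I_q$

By (5.1) and Lemma 3.1(c), the $\omega_\lambda^n$-mass of $X_B$ is $\lessapprox J_B$. Lemma 2.1 then gives $I_q(\lambda)\lessapprox J$.

For the converse, let $s\gtrapprox r$ be a common lower bound for all the numbers $s_a$, and put $r'=cs^2/r$. For a selected box $F$ and $|w|<1/2$, consider
$$g(\xi)=F\big(w+(M\xi,0)\big),\qquad\xi\in\mathbb B^q,$$
where the $q\times q$ matrix $M$ is chosen so that $g'(0)/r'$ is an isometry. Then $\|M\|\le r'/s$. Since $F=O(r)$, the nonlinear part of $g$ is at most $Cr\|M\|^2\le r'$. Thus $g$ is a $q$-disc of radius $r'$.

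By property 3 of boxes and Lemma 2.1(b),
$$F(\tfrac12\mathbb B)\subset X(\lambda',1/t_0),\qquad\lambda'=(r')^{-2}.$$
These sets have bounded overlap, and each has $\omega_{\lambda'}^n$-mass $\gtrapprox1$ by (5.1). Hence $J\lessapprox I_q(\lambda')$.

### 6.3. The upper bound for $N_q$

Let $\alpha$ lie in the span of the eigenforms with eigenvalue at most $c_1\lambda$. We first show that $\alpha$ is concentrated on the sets $X_B$.

Let $x\in Z$ be a point which is not wide. In each coordinate $q$-plane, choose a smooth function $f>0$ on the closed ball of radius $2r$ such that $f\ge1$ on the projection of $S(x)$ and
$$\int f\le2r^{2q}(\log\lambda)^{-4q}.$$
Let $v$ be the convex solution of $\det D^2v=f$ with zero boundary values [GT, Chapter 17]. Its Laplacian is at least $2q$ on the projection. Alexandrov's estimate [GT, Section 9.1] gives $|v|\le Cr^2(\log\lambda)^{-2}$.

Add these functions over all coordinate $q$-planes and rescale. Every complex $q$-plane projects onto some coordinate $q$-plane with bounded distortion. We therefore obtain a smooth plurisubharmonic function $v_x$ on $2B$ with
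$$|v_x|\le c_0,\qquad\operatorname{tr}_qv_x\ge c\lambda\log^2\lambda\ \text{ on }S(x).$$
For wide $x$, put $v_x=0$.

Choose a finite set $Z_0\subset Z$ such that $\max_{x\in Z_0}k_x(z)\ge\log K(z,z)-c_0$ on $Z$. Let $\mathbf n$ be the outer normal at a point of $b\Omega\cap3B$, or $0$ if there is no such point. On $\overline\Omega\cap2B$, let $\phi$ be the regularized maximum, with parameter $c_0$, of the constant $0$ and the functions
$$k_x(z-\varepsilon\mathbf n)+v_x(z),\qquad x\in Z_0.$$
The points $z-\varepsilon\mathbf n$ are at distance at least $c\varepsilon$ from $bU$. So $\phi$ is smooth and plurisubharmonic, and $0\le\phi\le C\log\lambda$.

For $z\in Z$, Cauchy's estimates show that the translation by $\varepsilon\mathbf n$ changes $e^{k_x/2}$ by $o(1)$, whereas $K(z,z)\ge c\lambda^n$. Consequently, only those $x$ with $z\in S(x)$ contribute to the regularized maximum near $z$. If $z\notin X_B$, none of them is wide. Thus
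$$\operatorname{tr}_q\phi\ge c\lambda\log^2\lambda\quad\text{on }Z\setminus X_B.$$

Take cut-off functions $\chi_B\in C_0^\infty(B)$ with $\sum\chi_B^2=1$ on $\overline\Omega$ and $|\nabla\chi_B|\le C/r$. Then $\sum_BQ(\chi_B\alpha)\le C\lambda\|\alpha\|^2$. Parts (a) and (b) of Proposition 2.1 now yield
$$\|\alpha\|^2\le2\sum_B\int_{X_B}|\alpha|^2.\tag{6.2}$$

Let $f_B$ be the coefficientwise Bergman projection of $\alpha|_U$. Hörmander's $L^2$ estimate on $U$ gives
$$\|\alpha-f_B\|_U^2\le Cr^2\|\bar\nabla\alpha\|_U^2.$$
Require $f_B$ to vanish to order $l=\lceil CL\log\lambda\rceil$ at every centre $F^k(0)$, for every $B$. These are $\lessapprox J$ linear conditions on $\alpha$.

We have $|f_B|\le\lambda^C\|\alpha\|_U$ on $U'$. The Schwarz lemma improves this by the factor $2^{-l}$ on each ball $B_{F^k(0)}$. By Lemma 3.1(a), and for a suitable constant in the definition of $l$,
$$|f_B|\le2^{-l/(2L)}\lambda^C\|\alpha\|_U\le\|\alpha\|_U\quad\text{on }X_B.$$
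Substituting in (6.2) and using $\|\bar\nabla\alpha\|^2\le c_1\lambda\|\alpha\|^2$, we obtain
$$\|\alpha\|^2\le C(c_1+r^{2n})\|\alpha\|^2.$$
For small $c_1$ this forces $\alpha=0$. Hence $N_q(c_1\lambda)\lessapprox J$.

### 6.4. The lower bound for $N_q$

We may keep only a fixed proportion of the boxes. So assume that the balls $RB$ are at mutual distance at least $r$, and that all boxes use the same $q$ coordinates $z'$. Write $w=(w',w'')$ accordingly.

On each box, $z'$ covers a set of measure $\gtrapprox r^{2q}$ as $|w'|<1/4$. So for each $B$, some value $\zeta\in\mathbb C^q$ is attained in this way by $\gtrapprox J_B$ boxes. Keep only these, and write
$$y^k=F^k(w^k),\qquad(w^k)''=0,\qquad|w^k|<\tfrac14,\qquad(y^k)'=\zeta.$$
Altogether $J'\gtrapprox J$ boxes remain.

*Interpolation.* Let $G^k$ be the inverse of $F^k$. Fix $\chi\in C_0^\infty(\frac12\mathbb B)$ equal to $1$ near $0$. Let $\chi_k=\chi(G^k-w^k)$ on $F^k(\mathbb B)$, and let $\chi_k=0$ elsewhere. The boxes are disjoint and nondegenerate. Hence, for some $M$ with $1\le M\lessapprox1$, the function
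$$M\phi_{E_*}+n\sum_k\chi_k\log|G^k-w^k|^2$$
is plurisubharmonic on $U$. Correct $\chi_k$ by Hörmander's solution with this weight. We obtain holomorphic functions $f_k$ on $U$ with
$$f_k(y^l)=\delta_{kl},\qquad\|f_k\|_U\le\lambda^{CM}.$$

*Dual families of forms.* Let $s$ be as in Section 6.2. Choose

- a cut-off function $\chi'(z')$, supported in $\{|z'-\zeta|<s/4\}$ and equal to $1$ for $|z'-\zeta|\le s/8$;
- a smooth $(0,q)$-form $\mu$ on $\mathbb C^q$ whose coefficient is radial about $\zeta$ and supported in $\{|z'-\zeta|<s/16\}$, with $\int\mu\wedge dz'=1$;
- a smooth radial form $\mu''$ of top degree on $\mathbb C^{n-q}$, supported in $\{|w''|<1/4\}$, with integral $1$;
- a cut-off function $\tilde\chi\in C_0^\infty(RB)$, equal to $1$ on $\frac R2B$.

Put $\alpha_k=\tilde\chi f_k\,\mu$. Define a smooth $(0,q)$-form $\beta_l$, compactly supported in $F^l(\mathbb B)$, by
$$\langle\alpha,\beta_l\rangle=\int_{F^l(\mathbb B)}\alpha\wedge\chi'\,dz'\wedge(G^l)^*\mu''.$$
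The mean value property in $w'$ and $w''$ gives
$$\langle\alpha_k,\beta_l\rangle=f_k(y^l)=\delta_{kl}.$$
Forms belonging to different balls have disjoint supports. The $L^2$ norms of $\alpha_k$ and $\bar\partial\alpha_k$, and the $C^2$ norm of $\beta_l$, are at most $\lambda^{CM}$.

The form $dz'\wedge(G^l)^*\mu''$ is closed and has type $(n,n-q)$. By Stokes' theorem, $\bar\partial^*\beta_l$ vanishes where $|z'-\zeta|<s/8$. Also $\bar\partial\alpha_k$ vanishes on $\frac R2B$. Therefore, in the identity
$$\frac d{dt}\langle e^{-t\Box}\alpha_k,\beta_l\rangle=-\langle e^{-t\Box}\bar\partial\alpha_k,\bar\partial\beta_l\rangle-\langle e^{-t\Box}\alpha_k,\bar\partial\bar\partial^*\beta_l\rangle,$$
the two forms in each pairing on the right have supports at distance at least $cs$.

Put
$$M_1=M\log^2\lambda,\qquad t=s^2/M_1,\qquad\lambda''=M_1/t\lessapprox\lambda.$$
Let $\Pi$ be the spectral projection of $\Box$ on $[0,\lambda'']$, so that $\|(1-\Pi)e^{-t\Box}\|\le e^{-M_1}$. With Proposition 2.1(c) we obtain
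$$\langle\Pi e^{-t\Box}\alpha_k,\beta_l\rangle=\delta_{kl}+O\big(\lambda^{CM}e^{-cM_1}\big).$$
The error is smaller than every power of $1/\lambda$, and the matrix has size $J'\le\lambda^C$. So the matrix is invertible, and
$$N_q(\lambda'')=\operatorname{rank}\Pi\ge J'.$$
This proves (6.1), after replacing $\lambda'$ by $\max(\lambda',\lambda'')$. The proof of Theorem 1.1 is complete. ∎

## 7. Proofs of Theorem 1.2 and Theorem 1.3

### 7.1. Proof of Theorem 1.2

We adapt to counting functions the method by which Kohn [Ko] and Khanh [Kh] transfer estimates between $\Omega$ and $b\Omega$. Put
$$Q_b(w)=\|\bar\partial_bw\|^2+\|\bar\partial_b^*w\|^2+\|w\|^2 .$$

We begin with two elementary facts. First,
$$N_q^b(\lambda)\ge c\lambda^n.\tag{7.1}$$
To see this, use bump forms on disjoint sets of size $r$ in the complex tangential directions and $r^2$ in the remaining direction. Second, the conjugate linear Hodge star on $b\Omega$ exchanges the degrees $q$ and $n-1-q$, and preserves $Q_b$ up to constant factors.

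Identify forms on $b\Omega$ with ambient forms whose normal component is zero. Let $\mathcal P$ be the coefficientwise Poisson extension. Let $\mathcal Dw$ be the boundary value of the derivative of $\mathcal Pw$ in the normal $(0,1)$-direction.

The $L^2$ norm of a harmonic function is comparable to the $W^{-1/2}$ norm of its trace. The traces of the harmonic forms $\bar\partial\mathcal Pw$ and $\bar\partial^*\mathcal Pw$ equal $\bar\partial_bw$ and $\bar\partial_b^*w$, modulo smooth multiples of $w$ and $\mathcal Dw$. Moreover, $\|\mathcal Dw\|_{-1/2}^2\le CQ(\mathcal Pw)$ by Proposition 2.1(a).

Let $\Lambda$ be an invertible elliptic operator of order $1/2$ on boundary forms, with scalar principal symbol. Commuting $\Lambda$ with the operators above gives
$$\|\mathcal P\Lambda w\|\asymp\|w\|,\qquad Q(\mathcal P\Lambda w)\asymp Q_b(w)+\|\mathcal Dw\|^2.\tag{7.2}$$

*Lower bound.* Let $\alpha$ be a combination of eigenforms of $\Box$ with eigenvalue at most $\lambda$. It is smooth up to the boundary. Write $\alpha=\mathcal P\Lambda w+\alpha_0$, where $\alpha_0$ vanishes on $b\Omega$. Then
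$$\|\alpha_0\|_{W^1}^2\le C\|\Delta\alpha\|_{W^{-1}}^2\le CQ(\alpha).$$
By Weyl's law for the Dirichlet Laplacian on $\Omega$, we have $\|\alpha_0\|\le\frac12\|\alpha\|$ on a subspace of codimension $O(\lambda^n)$. On that subspace, $\alpha\mapsto w$ is injective, and (7.2) gives $Q_b(w)\le C\lambda\|w\|^2$. Together with (7.1) and the Hodge star, this shows that
$$N_{q^*}(\lambda)\le CN_q^b(C\lambda).$$

*Upper bound.* Let $1=\Gamma^++\Gamma^0+\Gamma^-$ be Kohn's microlocal partition of unity. Here $\Gamma^+$ is supported near the half of the characteristic cone on which boundary values of holomorphic functions are singular. Each piece satisfies $Q_b(\Gamma w)\le CQ_b(w)$. For local tangential $(0,1)$-fields $\bar L_j$, the microlocal basic estimates [Ko] state that
$$\|\Gamma^0w\|_{W^1}^2+\sum_j\|\bar L_j\Gamma^+w\|^2\le CQ_b(w).$$

Up to a nonzero factor, $\mathcal D$ has principal symbol $|\xi|-\tau$. Here $\xi=(\xi',\tau)$ and $\tau$ is the characteristic variable. On the support of $\Gamma^+$ this symbol equals $|\xi'|^2/(|\xi|+\tau)$, which is a combination of the symbols of the $\bar L_j$ with coefficients of order zero. Hence $\|\mathcal D\Gamma^+w\|^2\le CQ_b(w)$, and (7.2) gives
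$$Q(\mathcal P\Lambda\Gamma^+w)\le CQ_b(w).$$
The conjugate linear star exchanges the two halves of the cone. So the same argument applies to $\Gamma^-w$ in degree $n-1-q$. By the min-max principle,
$$N_q^b(\lambda)\le N_q(C\lambda)+N_{n-1-q}(C\lambda)+C\lambda^{n-1/2}.$$

Theorem 1.2 now follows from Theorem 1.1, because $I_q$ decreases with $q$ and $I_q\ge c\lambda^n$. ∎

### 7.2. Proof of Theorem 1.3

Choose $\rho$ real analytic near $b\Omega$. Define $\tilde\delta_q\ge\delta_q$ by using only those $q$-discs whose components are algebraic of degree $\le d$. Let $\tilde I_q\le I_q$ be the corresponding integral.

The mass estimate and part (b) of Lemma 2.1 hold for $\tilde\delta_q$, with the same proofs. The discs constructed in Section 6.2 belong to the restricted class. So $J\lessapprox\tilde I_q(\lambda')$, and Theorems 1.1 and 1.2 hold with $\tilde I_q$ in place of $I_q$. The point is that $d$ does not depend on $\eta$.

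The restricted discs form a semialgebraic family. Indeed, the graph of each component is the closure of a union of cells in a cylindrical decomposition of the zero set of its polynomial over $\mathbb B^q$. The remaining conditions on a disc are first order. Consequently $\tilde\delta_q(p,r)$ is globally subanalytic for small $r$, and $\tilde I_q$ is a parameter integral of a globally subanalytic function.

By the theorem of Comte, Lion and Rolin [CLR], such an integral is a polynomial in globally subanalytic functions and their logarithms. Expanding these functions in Puiseux series at infinity, we obtain
$$\tilde I_q(\lambda)\asymp\lambda^{\sigma_q}(\log\lambda)^{k}$$
with $\sigma_q\in\mathbb Q$ and an integer $k\ge0$. This gives the stated asymptotics. The inequalities $\sigma_1\ge\dots\ge\sigma_{n-1}\ge n$ follow from Corollary 1.1 and the corresponding properties of $I_q$. ∎

## 8. Some Examples

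Our first example is a complex analogue of condition (A) in [CC, Theorem 1.5].

**Example 8.1.** Let $\mu_1\le\dots\le\mu_{n-1}$ be the eigenvalues of the Levi form. Suppose that (F) holds and that
$$\int_{b\Omega}\frac{\mu_{q+1}\cdots\mu_{n-1}}{\mu_q^{\,n-q}}\,dS<\infty.$$
Then $N_q(\lambda)=\lambda^{n+o(1)}$, as for strongly pseudoconvex domains.

To see this, let $g$ be a $q$-disc with $|\rho\circ g|\le2\delta_q$. All derivatives of $\rho\circ g$ are bounded on $\frac12\mathbb B^q$, and $\delta_q\ge\lambda^{-A}$. By interpolation, its first and second derivatives at $0$ are $\lessapprox\delta_q$. This gives $r^2\mu_q\lessapprox\delta_q$. In (1.2) we thus have $\tau\lessapprox\lambda/\mu_q$, and so $I_q(\lambda)\lessapprox\lambda^n$.

In the next two examples $\rho=|f|^2-1$, where $f$ is a polynomial map. If $g(0)=p\in b\Omega$, then $\rho\circ g$ and $|f\circ g-f(p)|^2$ have the same means over spheres. They are equal if $g$ lies in the hypersurface $\langle f,f(p)\rangle=1$. These two facts give the lower and upper bounds for $\delta_q$ used below.

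**Example 8.2 (complex ellipsoids).** Let
$$\rho=\sum_{j=1}^n|z_j|^{2m_j}-1,\qquad m_1\ge\dots\ge m_n\ge1,\quad m_q\ge2.$$
Where $|p_k|\ge c$, the Levi eigenvalues are comparable to $|p_j|^{2m_j-2}$, $j\ne k$. There $\delta_q(p,r)$ is comparable to the $q$-th smallest of the numbers $r^2(|p_j|+r)^{2m_j-2}$, $j\ne k$.

Put $b=\sum_{j\le q}(m_j-1)^{-1}$. Integrating first in $p$, we find
$$I_q(\lambda)\asymp\int_\lambda^{\lambda^{m_q}}\lambda^q\,\tau^{n-1-q}(\lambda/\tau)^{b}\,d\tau.$$
Therefore
$$\sigma_q=n+(m_q-1)\max(0,\ n-q-b).$$

**Example 8.3.** For $m\ge3$, let $\Omega\subset\mathbb C^3$ be defined by
$$\rho=|z_1z_2|^2+|z_1|^{2m}+|z_2|^{2m}+|z_3|^2-1.$$
The weakly pseudoconvex points form the circle $z_1=z_2=0$. Near it, put $t=|z_1|+|z_2|$. The Levi eigenvalues are comparable to $t^{2m-2}$ and $t^2$, so they are not comparable to each other.

The lower bound above gives $\delta_1\ge cr^2(t+r)^{2m-2}$. For $t\ge Cr$, this bound is attained up to a constant by discs in the hyperbolas $z_1z_2=\mathrm{const}$. Hence
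$$I_1(\lambda)\asymp\lambda^3\int_r^1t^{6-4m}\,t^3\,dt\asymp\lambda^{2m-2}.$$
On $(0,1)$-forms, the eigenvalues of both $\Box$ and $\Box_b$ therefore satisfy $\lambda_k=k^{\frac1{2m-2}+o(1)}$.
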